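\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\lh}{\widehat{\ell}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\Gal}{\operatorname{Gal}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Equivariant J-homomorphisms and a product formula for number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Clausen attached J-homomorphisms to the completions of $\Q$ and proved a product formula for them, which lifts quadratic reciprocity to stable homotopy theory. We prove a product formula for every number field and every finite group $G$, with values in genuine $G$-spectra. On $\pi_2$ it gives Hilbert's reciprocity law for $n$-th powers, as Clausen had proposed. We also compute it in all higher even degrees. It accounts for every relation among the higher Hilbert symbols, apart from one relation of order two in cases which we determine exactly.
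\end{abstract}

\tableofcontents

\section*{Preface}
\subsection{Introduction}

\textit{Notation.} Throughout, $G$ is a finite group, $F$ is a number field, $L$ is a local field of characteristic zero, and $\ell$ is a prime. We write $Sp^G$ for the $\infty$-category of genuine $G$-spectra and $\pi_n^G$ for the $n$-th $G$-equivariant stable stem.\\

In \cite{c1}, Clausen constructs maps $J_{\Q_p}\colon K(\Q_p)_{\geq 2}\to Pic(Sp)$ to accompany the real J-homomorphism, and shows that the product of all of them vanishes on $K(\Q)_{\geq 2}$. On $\pi_2$ the target is a group of order two, and one obtains quadratic reciprocity. A group of order two has no room for the higher power residue symbols. In Section 6.3 of \cite{c1} it is proposed that these should come from J-homomorphisms which are equivariant for a group of roots of unity.

Our main theorem supplies equivariant J-homomorphisms, and their product formula, for an arbitrary finite group.

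\begin{theorem}\label{product}
For all $G$, $L$ and $\ell$ there is a map of spectra
$$J^G_L\colon K(L[G])\to Pic(Sp^G_{\lh}).$$
For archimedean $L$ it is given by $V\mapsto S^V$, and in general the geometric $H$-fixed points of the sphere attached to $V$ are $\ell$-adically the sphere attached to $V^H$. As $\ell$ varies, these maps assemble to
$$J^G_L\colon K(L[G])_{\geq 2}\to Pic(Sp^G).$$
For every number field $F$, the composites
$$K(F[G])\to K(F_v[G])\to Pic(Sp^G_{\lh}),$$
indexed by all places $v$ of $F$, have a canonical product, and this product has a canonical nullhomotopy. The same holds for the composites $K(F[G])_{\geq 2}\to K(F_v[G])_{\geq 2}\to Pic(Sp^G)$.
\end{theorem}

For $G=1$ and $F=\Q$ the last sentence is Clausen's theorem (Appendix \ref{compare}). The passage to $1$-connected covers in that sentence cannot be avoided (Proposition \ref{cover}).

To extract arithmetic from Theorem \ref{product}, take a representation $\rho$ of $G$ over $L$. Composing $J_L^G$ with $V\mapsto V\otimes_L\rho$ gives a map $J_{L,\rho}$ defined on $K(L)$, and hence homomorphisms
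$$J_{L,\rho}\colon K_n(L)\to \pi_{n-1}^G\qquad (n\geq 2).$$
For a cyclic group $\mu$, the tom Dieck splitting provides a projection $\kappa\colon\pi_1^\mu\to H_1(\mu)=\mu$.

\begin{theorem}\label{hilbert}
Let $\mu\subset L^\times$ be a subgroup of order $n$, acting on $\rho=L$ by multiplication. Then $\kappa\circ J_{L,\rho}\colon K_2(L)\to\mu$ is the $n$-th power Hilbert symbol, up to a sign which depends only on conventions.
\end{theorem}

So if $F$ contains the $n$-th roots of unity, $\pi_2$ of the product formula reads $\prod_v(a,b)_{n,v}=1$. This carries out the proposal of \cite{c1}. The proof of Theorem \ref{hilbert} is local, and treats the tame, wild and real places alike. The resulting proof of Hilbert reciprocity uses no global class field theory.

The introduction of \cite{c1} also raises the question of how the product formula is related, in higher degrees, to the Moore sequences of Banaszak \cite{ban}. For $i\geq 1$ and $k$ a number field or a $p$-adic field, let $W_i(k)$ be the Galois coinvariants of $\widehat{\Z}(i)$. This is a finite cyclic group, of order $w_i(k)$. For $p$-adic $L$ there is a higher Hilbert symbol $h_L\colon K_{2i}(L)\to W_i(L)$. On the topological side, a complex representation $\rho$ gives the classical J-homomorphism $ku\to Pic(Sp^G)$, $V\mapsto S^{V\otimes\rho}$. Let
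$$j_i(\rho)\in\pi^G_{2i-1}$$
be the image of the Bott class $\beta^i$. We also regard $\beta^i$ as a generator of $\widehat{\Z}(i)$, and for a representation over a subfield of $\CC$ we apply $j_i$ to the complexification.

\begin{theorem}\label{image}
Let $L$ be $p$-adic, and fix an isomorphism of fields $\overline{L}\simeq\CC$. For any representation $\rho$ of $G$ over $L$ and any $i\geq 1$, the rule $\beta^i\mapsto j_i(\rho)$ defines a homomorphism $\theta_\rho\colon W_i(L)\to\pi^G_{2i-1}$, and
$$J_{L,\rho}=\pm\,\theta_\rho\circ h_L\quad\text{on }K_{2i}(L),$$
with a sign depending only on $i$.
\end{theorem}

For $G=1$ this shows that in even degrees the $p$-adic image of J is the complex image of J. At the prime $2$ that was left as an expectation at the end of Section 4 of \cite{c1}.

Finally, one can ask whether the product formulas give all the relations among local symbols. Write $\overline{K}_{2i}(L)=\varprojlim_N K_{2i}(L)/N$.

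\begin{theorem}\label{complete}
Let $F\subset\CC$ be a number field and $i\geq 1$. For every representation $\rho$ of $G$ over $F$, the sequence
$$K_{2i}(F)\longrightarrow\bigoplus_v\overline{K}_{2i}(F_v)\xrightarrow{\ \sum_v J_{F_v,\rho}\ }\pi^G_{2i-1}$$
is a complex, whose homology is cyclic of order $w_i(F)/\operatorname{ord} j_i(\rho)$. There is a choice of $(G,\rho)$ for which it is exact, except in the following two cases:
\begin{enumerate}
\item $i\equiv 0\pmod 4$ and $F$ has a real place;
\item $i\equiv 3\pmod 4$ and $-1$ is not a sum of two squares in $F$.
\end{enumerate}
In these cases the least order of the homology, over all $(G,\rho)$, is two.
\end{theorem}

\subsection{Outline of contents}

Section \ref{background} collects the results which we quote.

Section \ref{construction} constructs the J-homomorphisms. The idea is to imitate the definition of Haar measure, with compactly supported maps to spheres in place of compactly supported functions. This gives a functor to orthogonal spectra on the point-set level, and so gives genuine $G$-spectra for all $G$ at once. Section \ref{proof} then proves Theorem \ref{product}.

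Sections \ref{hilbsect} and \ref{imsect} prove Theorems \ref{hilbert} and \ref{image}. Both rest on one observation: an automorphism of a genuine $G$-sphere is determined by its degrees on geometric fixed points, and for us those degrees are values of the cyclotomic character.

Section \ref{compsect} proves Theorem \ref{complete} by computing the order of $j_i(\rho)$. Section \ref{remarks} contains closing remarks, and Appendix \ref{compare} compares our maps for $G=1$ with those of \cite{c1}.

\subsection{Earlier work}

The closest work is Clausen's. In \cite{c3}, Section 11, he reproves the nonequivariant product formula, $\ell$-adically and without connective covers, using six functors on condensed anima. The use of the inclusion of a rational vector space in its ad\`{e}les, and the analogy with Haar measure, are his (see already \cite{c1}, Section 6.2). In \cite{c2} he derives Artin reciprocity from the $K(1)$-localized nonequivariant formula, together with bounds on the cohomological dimension of number fields. At the wild place, our spheres are colimits of classifying spaces along transfers, as in Beaudry--Goerss--Hopkins--Stojanoska \cite{bghs}. These constructions give spheres with a group action in the Borel sense. What we add is the genuine equivariant product formula and the calculations in Theorems \ref{hilbert}--\ref{complete}.

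That the tame symbol is a determinant of free $\mu$-sets goes back to Gauss's lemma, and was emphasized by Kapranov and Smirnov \cite{ks}. Hill \cite{hill} proves the power reciprocity law by a related geometric method; in Section 7.2 he notes the lack of a local definition and a local identification of his symbols at the wild places. A different K-theoretic approach to wild symbols is due to Braunling \cite{br}. Section \ref{imsect} borrows Sullivan's Galois action on spheres \cite{sul} and the classes of Harris and Segal \cite{hs}, and Proposition \ref{order} is a calculation in the style of Atiyah and Tall \cite{at}.

\section{Background and notation}\label{background}

\subsection{Equivariant spectra}\label{equiv}

We write $S$ for the unit of $Sp^G$. An orthogonal spectrum with a $G$-action determines an object of $Sp^G$, and this functor is lax symmetric monoidal (\cite{mm}; \cite{ns} Thm.\ A.7). For $N$ normal in $G$, the geometric fixed point functor $\Phi^N\colon Sp^G\to Sp^{G/N}$ is symmetric monoidal, preserves colimits, sends $\Sigma^\infty Y$ to $\Sigma^\infty Y^N$, and is left inverse to inflation. By restricting first we get functors $\Phi^H\colon Sp^G\to Sp$ for all subgroups $H$, and these are jointly conservative. The category $Sp^G_{\lh}$ is the localization at the $\ell$-adic equivalences, that is, the maps which are equivalences modulo $\ell$.

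We use two further facts.

\begin{enumerate}
\item[(E1)] The fixed point spectrum $S^G$ is the group completion of the groupoid of finite $G$-sets, a $G$-set going to its Euler characteristic (Barratt--Priddy--Quillen, Segal, tom Dieck; see \cite{gm}). Products, restrictions and geometric fixed points correspond to the evident operations on $G$-sets. Thus
$$\pi_n^G=\bigoplus_{(H)}\pi_n^s\big(B(N_GH/H)_+\big),$$
which is finite for $n>0$. The ring $\pi_0^G$ is the Burnside ring, and an element of $\pi_0^G\otimes\Z_\ell$ is determined by its \emph{marks}, which are its degrees on the $\Phi^H$.

\item[(E2)] If $G$ is an $\ell$-group, the forgetful functor $Sp^G_{\lh}\to Fun(BG,Sp_{\lh})$ is fully faithful on completions of finite $G$-spectra. This is the Segal conjecture \cite{car}.
\end{enumerate}

\begin{lemma}\label{detect}
The maps $\Phi^N\circ\operatorname{res}^G_H\colon\pi_n^G\otimes\Z_\ell\to\pi_n^{H/N}\otimes\Z_\ell$, where $H/N$ runs through the subquotients of $G$ which are $\ell$-groups, are jointly injective.
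\end{lemma}
\begin{proof}
Let $x\neq 0$, choose $N$ maximal such that the component $x_N$ in (E1) is nonzero, and put $Q=N_GN/N$. Taking $N$-fixed points kills the other orbit types which occur in $x$, and it identifies sums of copies of $G/N$ with free $Q$-sets. So it takes $x$ to $x_N$, in the summand $\pi_n^s(BQ_+)\otimes\Z_\ell$ of $\pi_n^Q\otimes\Z_\ell$. On this summand, restriction to an $\ell$-Sylow subgroup of $Q$ is the transfer, which is injective.
\end{proof}

\subsection{K-theory and infinite products}\label{sums}

For a ring $R$, the spectrum $K(R)$ is the group completion of the groupoid of finitely generated projective modules. So a symmetric monoidal functor from this groupoid to the invertible objects of $\mathcal{C}$ gives a map $K(R)\to Pic(\mathcal{C})$, and a monoidal natural equivalence gives a homotopy. We have $\pi_nPic(Sp^G)=\pi^G_{n-1}$ for $n\geq 2$. These groups being finite,
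\begin{equation}\label{fracture}
Pic(Sp^G)_{\geq 2}\simeq\prod_\ell Pic(Sp^G_{\lh})_{\geq 2}.
\end{equation}

As in \cite{c1} Appendix A, to form the product of an infinite family of maps $f_v\colon X\to P$ is to give a map $X\to\bigvee_vP$ and identify its components with the $f_v$. The product is then the composite with the fold map $\bigvee_vP\to P$. On each homotopy class of $X$, almost all $f_v$ vanish, and the product induces their sum.

\subsection{Local symbols}\label{local}

Let $\chi$ be the $\ell$-adic cyclotomic character, and let $\rec$ be the local reciprocity map, sending uniformizers to arithmetic Frobenius elements. Put
$$d_L=\chi\circ\rec\colon L^\times\to\Z_\ell^\times.$$
Then $d_L=d_{\Q_p}\circ N_{L/\Q_p}$, and $d_\R$ is the sign. For $u\in\Z_p^\times$, the value $d_{\Q_p}(p^ku)$ is $p^k$ if $p\neq\ell$ and $u^{-1}$ if $p=\ell$ (\cite{serre} Ch.\ XIV). The Hilbert symbol is $(a,b)_n=\rec(a)(b^{1/n})/b^{1/n}$. We also need the following.

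\begin{enumerate}
\item[(L1)] The group $K_2(\CC)$ is divisible. If $L\neq\CC$ and $\mu(L)$ is its full group of roots of unity, then the Hilbert symbol $K_2(L)\to\mu(L)$ has divisible kernel (Moore; \cite{milnor} Appendix).

\item[(L2)] The map $K(\CC)\to ku$ is an $\ell$-adic equivalence, and $Aut(\CC)$ acts on $\pi_{2i}K(\CC)_{\lh}=\Z_\ell(i)$ through $\chi^i$. For archimedean $L$ and $i\geq 1$ the group $\overline{K}_{2i}(L)$ vanishes, except that it is $\Z/2$ if $L=\R$ and $i\equiv 1\pmod 4$ (\cite{suslin}).

\item[(L3)] Let $L$ be $p$-adic and $i\geq 1$. The Galois descent spectral sequence gives a map $\pi_{2i-1}K(L)_{\lh}\to H^1(L,\Z_\ell(i))$, which for $i=1$ is the Kummer map, and an isomorphism $\pi_{2i}K(L)_{\lh}\simeq H^2(L,\Z_\ell(i+1))$. These are compatible with transfers and, up to sign, with products (\cite{df}, \cite{thomason}, \cite{kbook} VI.7).

\item[(L4)] If $\mu\subset\CC^\times$ has order $m=\ell^k>2$, then the image of $\pi^s_{2i-1}(B\mu_+)\to K_{2i-1}(\CC)$ contains an element of order $m\ell^{v_\ell(i)}$ (\cite{hs}; see \cite{kbook} VI.2).
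\end{enumerate}

Local duality identifies $H^2(L,\Z_\ell(i+1))$ with $W_i(L)\otimes\Z_\ell$, and together with (L3) this defines $h_L$. Since $\pi_{2i}K(L)_{\lh}$ is finite, $h_L$ induces an isomorphism $\overline{K}_{2i}(L)\simeq W_i(L)$. Under it, the transfer for $L'/L$ becomes the projection $W_i(L')\to W_i(L)$.

\subsection{The Moore sequence}

For every number field $F$ and $i\geq 1$ there is an exact sequence
\begin{equation}\label{moore}
K_{2i}(F)\to\bigoplus_v\overline{K}_{2i}(F_v)\to W_i(F)\to 0,
\end{equation}
whose second map is the projection $W_i(F_v)\to W_i(F)$ at each finite place. See \cite{moore} for $i=1$, \cite{ban} for odd primes, and \cite{rw}, \cite{ost} for the prime $2$. It is obtained from the Poitou--Tate sequence for $H^2(R,\Z_\ell(i+1))$, where $R$ runs through rings of $S$-integers containing $1/\ell$. The group $K_{2i}(R)$ maps onto this $H^2$, except that for $\ell=2$ and $i\equiv 3\pmod 4$ its image consists of the classes which vanish at the real places (\cite{kbook} VI.8--9). We use \eqref{moore} only for Theorem \ref{complete}.

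\section{The equivariant J-homomorphisms}\label{construction}

\subsection{Translation coinvariants}

A \emph{pair} $(X,\Gamma)$ is a second countable locally compact Hausdorff space $X$ with an action of a discrete group $\Gamma$. A morphism $(X,\Gamma)\to(X',\Gamma')$ is a homomorphism $\Gamma\to\Gamma'$ together with a $\Gamma$-equivariant pointed map $X'^+\to X^+$ of one-point compactifications. For example, open embeddings $X\to X'$ and proper maps $X'\to X$ give morphisms. Pairs form a symmetric monoidal category under cartesian product, with unit $(0,0)$.

Let $D(X)$ be the orthogonal spectrum with $n$-th space $Map_*(X^+,S^n)$, and let
$$C(X,\Gamma)=\big|\,[n]\mapsto(\Gamma^n)_+\wedge D(X)\,\big|$$
be the bar construction for the action of $\Gamma$. Smashing maps together makes $C$ a lax symmetric monoidal functor from pairs to orthogonal spectra. It therefore takes pairs with $G$-action to $Sp^G$, compatibly with restriction to subgroups.

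Call a pair with $G$-action \emph{admissible} if $X$ is $G$-homeomorphic to $U\times T$, where $U$ is a real representation and $T$ is a totally disconnected $G$-space.

\begin{lemma}\label{formal}
On admissible pairs, $C$ has the following properties.
\begin{enumerate}
\item It is a strong symmetric monoidal functor to $Sp^G$.
\item For $N$ normal in $G$ there is a monoidal natural equivalence $\Phi^NC(X,\Gamma)\simeq C(X^N,\Gamma^N)$.
\item For $G=1$ the spectrum $C(X,\Gamma)$ is bounded below. If $\Lambda=\Z/\ell^k$ and $d=\dim U$, then
$$H_n(C(X,\Gamma);\Lambda)\simeq H_{n+d}\big(\Gamma;H^d_c(X;\Lambda)\big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
Write $T^+$ as the limit of a tower of finite pointed $G$-sets $T_j$. Then $X^+$ is the limit of the finite $G$-complexes $Y_j=S^U\wedge T_j$. For a subgroup $H$ and representations $V,V'$, any pointed $H$-map $S^{V}\wedge X^+\to S^{V'}$ can be uniformly approximated by one factoring through some $S^V\wedge Y_j$, and nearby maps are $H$-homotopic. The same applies to homotopies. Hence the equivariant homotopy groups of $D(X)$ are the colimits of those of the duals $(\Sigma^\infty Y_j)^\vee$. Moreover, the degeneracies of the bar construction are inclusions of wedge summands, so its realization is a homotopy colimit. In $Sp^G$ we therefore have
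$$D(X)\simeq\colim_j(\Sigma^\infty Y_j)^\vee,\qquad C(X,\Gamma)\simeq\colim_{[n]\in\Delta^{op}}\Sigma^\infty_+\Gamma^n\wedge D(X).$$
Claim 1 follows, since duality is monoidal on finite complexes and both colimits are sifted.

For claim 2, consider the monoidal natural maps
$$C(X,\Gamma)\leftarrow C(X,\Gamma^N)\rightarrow C(X^N,\Gamma^N)\leftarrow\operatorname{inf}_{G/N}^GC(X^N,\Gamma^N).$$
Both $\Phi^N$ and inflation commute with colimits, smash products, duals of finite spectra, and suspension spectra. So by the formulas above the first two maps become equivalences under $\Phi^N$, and the third is an equivalence.

For claim 3, the first formula shows that $D(X)$ is $(-d)$-connective and that $H_{-*}(D(X);\Lambda)$ is the compactly supported \v{C}ech cohomology of $X$. This is concentrated in degree $d$, so the homotopy orbit spectral sequence collapses.
\end{proof}

Let $\A$ be the ring of ad\`{e}les of $\Q$. A finitely generated projective $\A[G]$-module $A$ is a locally compact group $A_\infty\times A_f$, with $A_\infty$ a real representation and $A_f$ totally disconnected. If $\Gamma\subseteq A$ is a $G$-stable subgroup, made discrete and acting by translation, then $(A,\Gamma)$ is admissible.

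Suppose $G=1$ and $\Gamma$ has dense image in $A_f$. The group $H^d_c(A;\Lambda)$ consists of the compactly supported locally constant functions on $A_f$. It is the colimit of the permutation modules $\Lambda[A_f/M]$ over the compact open subgroups $M\subseteq A_f$. So Shapiro's lemma gives
\begin{equation}\label{homology}
H_n(C(A,\Gamma);\Lambda)\simeq\colim_M H_{n+d}\big(\Gamma\cap(A_\infty\times M);\Lambda\big),
\end{equation}
where the transition maps are transfers. To evaluate this, recall that $H_*(B;\Lambda)=\bigwedge^*(B\otimes\Lambda)$ for any torsion-free abelian group $B$.

\subsection{Rational representations}

Here is the geometric content of the product formula.

\begin{proposition}\label{key}
Let $V$ be a finite-dimensional representation of $G$ over $\Q$, and let $A=V\otimes\A$. Then the maps
$$C(A,A)\leftarrow C(A,V)\rightarrow C(V,V)\leftarrow C(0,0)=S$$
are $\ell$-adic equivalences. Here the middle map is restriction to the closed discrete subgroup $V\subset A$, and the last map is extension by zero.
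\end{proposition}

All three maps are natural for isomorphisms of $V$, and monoidal for direct sum.

\begin{proof}
Since $A^H=V^H\otimes\A$, claim 2 of Lemma \ref{formal} reduces us to $G=1$. Claim 1 then reduces us to $V=\Q$. By claim 3 we can check the assertion on homology with coefficients in $\FF_\ell$.

The last map is an equivalence, because $D(\Q)$ is a sum of spheres which $\Q$ permutes simply transitively. By \eqref{homology}, the first map induces the colimit over $m$ of the maps
$$H_{n+1}(m\Z;\FF_\ell)\to H_{n+1}(\R\times m\widehat{\Z};\FF_\ell),$$
and these are isomorphisms. The transfers between the groups $m\Z$ are bijective on $H_1$, and are multiplication by the index on $H_0$. So the homology of $C(\A,\Q)$ is $\FF_\ell$, in degree zero.

It remains to see that the middle map is nonzero on $H_0$. The subset $\R\times\widehat{\Z}$ is open in $\A$, maps properly to $\R$, and meets $\Q$ in $\Z$. This gives a commutative square
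$$\xymatrix{C(\R,\Z)\ar[r]\ar[d] & C(\Z,\Z)\ar[d]^-{\simeq}\\ C(\A,\Q)\ar[r] & C(\Q,\Q).}$$
By Borsuk's homotopy extension theorem, $D(\R)\to D(\Z)$ is a levelwise Serre fibration, with fiber $D(\R-\Z)$. Hence the top map has fiber $C(\R-\Z,\Z)\simeq S^{-1}$, and is injective on $H_0$. But $H_0(C(\R,\Z);\FF_\ell)=H_1(\Z;\FF_\ell)\neq 0$, so the bottom map is nonzero on $H_0$ as well.
\end{proof}

\subsection{The definition, and low homotopy groups}

Any finitely generated projective $\A[G]$-module $A$ has a complement $A'$ with $A\oplus A'\simeq\Q[G]^r\otimes\A$. By Lemma \ref{formal} and Proposition \ref{key}, $C(A,A)\wedge C(A',A')$ is $\ell$-adically the unit. So $C(A,A)$ is invertible in $Sp^G_{\lh}$.

\begin{definition}
Let $J(A)$ be the inverse of $C(A,A)$ in $Sp^G_{\lh}$, and let $J\colon K(\A[G])\to Pic(Sp^G_{\lh})$ be the resulting map of spectra. If $L$ is a finite extension of $\Q_p$ with $p\leq\infty$, a representation of $G$ over $L$ is a projective $\A[G]$-module through $\A\to\Q_p$. We define $J^G_L$ to be the composite $K(L[G])\to K(\A[G])\to Pic(Sp^G_{\lh})$.
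\end{definition}

The integral maps are then defined by \eqref{fracture}. If $V$ is a real representation, then $(S^V)^\vee=C(V,0)\to C(V,V)$ is an $\ell$-adic equivalence, by \eqref{homology} applied to each $V^H$. Thus $J(V)\simeq S^V$. Lemma \ref{formal} gives the assertion of Theorem \ref{product} about geometric fixed points, and more precisely
\begin{equation}\label{fixed}
\Phi^N\circ\operatorname{res}^G_H\circ J_{L,\rho}\simeq J_{L,\rho^N}
\end{equation}
for every subquotient $H/N$. By construction, for a finite extension $L'/L$ the map $J_{L',\rho\otimes L'}$ is the transfer $K(L')\to K(L)$ followed by $J_{L,\rho}$.

\begin{lemma}\label{degree}
Let $\rho$ be a representation of $G$ over $L$. A scalar $a\in L^\times$ acts on $J(\rho)$ by the unit of $\pi_0^G\otimes\Z_\ell$ whose mark at $H$ is $d_L(a)^{\dim_L\rho^H}$.
\end{lemma}
\begin{proof}
By \eqref{fixed} and additivity we may assume $G=1$ and $\rho=L$. The transfer on $K_1$ is the norm, so we may also assume $L=\Q_p$. The real case is clear. In the other cases we use \eqref{homology} to find the action on $C(\Q_p,\Q_p)$, and then invert.

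If $p\neq\ell$, the homology is in degree zero and is generated by the characteristic function of $\Z_p$. Units fix this class. The scalar $p$ takes it to the class of the characteristic function of $p\Z_p$, and so acts by $1/p$.

If $p=\ell$, the homology is $\colim_kH_1(p^k\Z_p;\Lambda)$, in degree one. A unit $u$ acts by $u$. The scalar $p$ acts trivially, since it induces the same map $H_1(\Z_p)\to H_1(p\Z_p)$ as the transfer.
\end{proof}

\section{Proof of the product formula}\label{proof}

In this section we finish the proof of Theorem \ref{product}. Fix $\ell$ and put $P=Pic(Sp^G_{\lh})$. Let $J_{ad}\colon K(F[G])\to P$ be given by $V\mapsto J(V\otimes_F\A_F)$. Since $V\otimes_F\A_F=V\otimes_\Q\A$, Proposition \ref{key} provides a nullhomotopy of $J_{ad}$. What is left is to exhibit $J_{ad}$ as the product of the local maps in the sense of \ref{sums}.

Let $\Sigma_n$ be the set of places of $F$ which lie over $\infty$, over $\ell$, or over a prime $\leq n$. Let $R_n$ be the ring of $\Sigma_n$-integers, so that $K(F[G])=\colim_nK(R_n[G])$. For a set $T$ of places disjoint from $\Sigma_n$, let $\A_T$ be the restricted product of the $F_v$ with $v\in T$. If $M$ is a finitely generated projective $R_n[G]$-module, then $M\otimes\prod_{v\in T}\mathcal{O}_v$ is a $G$-stable compact open subgroup of $M_T:=M\otimes\A_T$. Its characteristic function is a morphism of pairs $(0,0)\to(M_T,M_T)$, and gives a map
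$$e_T\colon S\to C(M_T,M_T).$$
This is an $\ell$-adic equivalence, by \eqref{homology} applied to each $M_T^H$: the compact open subgroups are uniquely $\ell$-divisible, and their indices in one another are prime to $\ell$. The maps $e_T$ are natural and monoidal in $M$, and
\begin{equation}\label{mult}
e_{T\sqcup T'}=e_T\wedge e_{T'}.
\end{equation}
All of these identities hold already in the category of pairs.

Now let $f_n\colon K(R_n[G])\to\bigvee_{v\in\Sigma_n}P\to\bigvee_vP$ be the map with components $J^G_{F_v}$ for $v\in\Sigma_n$. The equivalences $e_{\{v\}}$ for $v\in\Sigma_{n+1}-\Sigma_n$ give a homotopy from $f_n$ to the restriction of $f_{n+1}$. These data define a map
$$f\colon K(F[G])\to\bigvee_vP$$
on the sequential colimit. Its $v$-component is given by $J^G_{F_v}$, because once $v\in\Sigma_n$ that is the $v$-component of $f_n$, and the homotopies are constant there.

The composite of $f_n$ with the fold map is $M\mapsto J(M\otimes\prod_{v\in\Sigma_n}F_v)$. Taking $T$ to be the complement of $\Sigma_n$, the map $e_T$ identifies this with the restriction of $J_{ad}$. By \eqref{mult}, these identifications are compatible with the homotopies from $f_n$ to $f_{n+1}$. Hence the composite of $f$ with the fold map is $J_{ad}$, which proves the $\ell$-adic formula.

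In each degree only finitely many $\ell$ contribute to \eqref{fracture}. So we also have $\bigvee_vPic(Sp^G)_{\geq 2}\simeq\prod_\ell\bigvee_vPic(Sp^G_{\lh})_{\geq 2}$, and the integral formula follows by taking $1$-connected covers and the product over $\ell$.\qed

\section{The Hilbert symbol}\label{hilbsect}

Let $\mu$ be a finite cyclic group. By (E1), an automorphism $f$ of a finite $\mu$-set has a class $[f]\in\pi_1^\mu$. After choosing a point in each free orbit, $f$ acts on the union of the free orbits by a monomial matrix with entries in $\mu$. The product of these entries is $\kappa[f]$.

\begin{proof}[Proof of Theorem \ref{hilbert}]
If $L=\CC$, both maps are trivial by (L1). Otherwise let $G=\mu(L)$, let $N$ be its order, and let $\zeta$ be a generator. The map for $\mu$ is obtained from the map for $G$ by restriction.

The order of $\zeta$ in $L^\times/L^{\times N}$ is $N$: if $\zeta^j=b^N$, then $b$ is a root of unity in $L$, so $b^N=1$. By Kummer theory and local class field theory, $a\mapsto(a,\zeta)_N$ is therefore onto $\mu(L)$. By (L1), the symbols $\{a,\zeta\}$ generate $K_2(L)$ modulo a divisible subgroup. It is thus enough to compare the two maps on these symbols, and we can do so one prime $\ell$ at a time.

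Let $R$ be the endomorphism spectrum of the unit of $Sp^G_{\lh}$. By Lemma \ref{degree}, the scalar $a$ acts on $J(L)$ by the unit $u\in\pi_0R$ with mark $d_L(a)$ at the trivial subgroup and mark $1$ at all others. That is,
$$u=1+m[G],\qquad m=\frac{d_L(a)-1}{N}\in\Z_\ell.$$
In the same way $u^{-1}=1+m'[G]$ for some $m'\in\Z_\ell$.

Up to a universal sign, $\{a,\zeta\}$ is the image of the stable top cell of the torus under the map $S^1\times S^1\to BL^\times\to\Omega^\infty K(L)$ given by $a$ and $\zeta$. To find its image in $Pic$, regard $J(L)$ as a local system on $S^1$ whose monodromy is the scalar $\zeta$. Then $a$ is an automorphism of this invertible local system. So it is multiplication by a unit
$$u+z\epsilon\in R^0(S^1)=\pi_0R\oplus\pi_1R\cdot\epsilon,$$
and the top cell goes to $\pm u^{-1}z$.

The point is that the scalar $\zeta$ is also an element of $G$. Pulling back actions along $G\times\Z\to G$, $(g,k)\mapsto g\zeta^k$, defines an exact symmetric monoidal functor
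$$Z\colon Sp^G_{\lh}\to Fun(S^1,Sp^G_{\lh}).$$
It takes $J(L)$ with its automorphism $a$ to the above local system with its automorphism $a$; this is already true for the orthogonal spectrum $C(L,L)$. Hence $u+z\epsilon=Z(u)$. For a finite $G$-set $Y$, the functor $Z$ takes $\Sigma^\infty_+Y$ to the suspension spectrum of the family of $G$-sets with monodromy $\zeta$. Taking Euler characteristics gives $Z[Y]=[Y]+[\zeta|_Y]\epsilon$. Therefore $z=m[\zeta|_G]$, and
$$\pm J_{L,\rho}\{a,\zeta\}=m[\zeta|_G]+mm'\,[G]\cdot[\zeta|_G].$$

Now restrict to $\mu$ and apply $\kappa$. The class $[G]\cdot[\zeta|_G]$ is that of the automorphism $1\times\zeta$ of $G\times G$. This permutes the $G$-basis $\{1\}\times G$, so it also permutes a $\mu$-basis, and $\kappa$ kills it. The automorphism $\zeta|_G$ permutes the $N/n$ orbits of $\mu$ cyclically, and $\kappa[\zeta|_G]=\zeta^{N/n}$. So the right side goes to $\zeta^{mN/n}$ in $\mu\otimes\Z_\ell$.

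On the other hand, $\zeta^{1/N}$ is a root of unity, on which $\rec(a)$ acts through the cyclotomic character. So $(a,\zeta)_N=\zeta^m$ in $G\otimes\Z_\ell$, and $(a,\zeta)_n=(a,\zeta)_N^{N/n}$ is $\zeta^{mN/n}$ too.
\end{proof}

\section{The image of J}\label{imsect}

In this section $L$ is $p$-adic and $\overline{L}$ is identified with $\CC$. The plan is to compare the action of a scalar $a$ on a $p$-adic sphere with the Galois action of $\rec(a)$ on a complex sphere.

We first recall that Galois action (\cite{sul}; see the proof of \cite{c1} Lemma 2.2). For a complex vector space $V$, the spectrum $S^V_{\lh}$ is the cofiber of the $\ell$-adic stable \'{e}tale homotopy types of the schemes $V-0\to V$. Hence the symmetric monoidal functor $V\mapsto S^V_{\lh}$ extends from linear injections to injections which are semilinear for an automorphism $\sigma$ of $\CC$. On $S^{\CC}_{\lh}$ the automorphism $\sigma$ has degree $\chi(\sigma)$.

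Fix $a\in L^\times$ and a lift $\sigma\in\Gal(\overline{L}/L)$ of $\rec(a)$. Put $u=d_L(a)=\chi(\sigma)$, and let
$$Y=(K(\CC)_{\lh})^{h\sigma}$$
be the fiber of $\sigma-1$. It receives a map from $K(L)$. By (L2), the boundary map $\partial\colon\Z_\ell(i)\to\pi_{2i-1}Y$ identifies its target with $\Z_\ell(i)/(u^i-1)$.

\begin{lemma}\label{galois}
Let $G$ be an $\ell$-group, $\rho$ a representation of $G$ over $L$, and $\mu\subset L^\times$ a finite $\ell$-group. Suppose that $y\in\pi^s_{2i-1}(B\mu_+)$ has image $\partial(c\beta^i)$ in $\pi_{2i-1}Y$, where $c\in\Z_\ell$. Then the product $a\cdot y\in K_{2i}(L)$ satisfies
$$J_{L,\rho}(a\cdot y)=\pm\, c\,j_i(\rho)\quad\text{in }\pi^G_{2i-1}\otimes\Z_\ell,$$
with a sign depending only on $i$.
\end{lemma}
\begin{proof}
By (E2), we may replace the target by the spectrum $Q$ of maps from $BG$ to $Pic(Sp_{\lh})$. A monoidal automorphism of a functor to invertible objects defines a map to the loops on the Picard spectrum. We get two maps
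$$\lambda_a,\lambda_\sigma\colon K(L)\to\Omega Q$$
in this way. The first comes from the automorphism $a$ of $V\mapsto J(V\otimes\rho)$, and satisfies $\lambda_a(y)=\pm J_{L,\rho}(a\cdot y)$. The second comes from the automorphism $1\otimes\sigma$ of $V\mapsto S_{\lh}^{V\otimes\rho\otimes_L\CC}$.

Let us compute $\lambda_\sigma(y)$. Since $\rho$ is defined over $L$, the Galois action makes $J_{\CC,\rho}\colon K(\CC)\to Q$ equivariant for $\sigma$, with $\sigma$ acting trivially on $Q$. Completing, passing to homotopy fixed points, and projecting from free loops to based loops, we obtain $\lambda\colon Y\to\Omega Q_{\lh}$. Its restriction to $K(L)$ is $\lambda_\sigma$, and $\lambda\circ\partial=\pm J_{\CC,\rho}$. Completion does not change $\pi_{2i}Q$, so $\lambda_\sigma(y)=\pm c\,j_i(\rho)$.

It now suffices to show that $\lambda_a$ and $\lambda_\sigma$ are homotopic on $\Sigma^\infty_+B\mu$. Put $\Pi=\mu\times G$, and let $\tau$ be $\rho$ with $\mu$ acting by scalars. By (E2), homotopy classes of maps $\Sigma^\infty_+B\mu\to\Omega Q$ are the same as units of $\pi_0^\Pi\otimes\Z_\ell$. So we only need to compare marks. By Lemma \ref{degree}, the unit corresponding to $\lambda_a$ has mark $u^{\dim\tau^H}$ at $H\subseteq\Pi$.

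The unit $t$ corresponding to $\lambda_\sigma$ is the one by which $\sigma$ acts on $S_{\lh}^{\tau\otimes\CC}$. Let
$$\iota\colon S_{\lh}^{\tau^H\otimes\CC}\to S_{\lh}^{\tau\otimes\CC}$$
be the inclusion. On its source $H$ acts trivially and $\sigma$ has degree $u^{\dim\tau^H}$. By naturality of the Galois action, $t\cdot\iota=u^{\dim\tau^H}\cdot\iota$ in $Fun(BH,Sp_{\lh})$. By (E2) the same equation holds in $Sp^H_{\lh}$. Since $\Phi^H\iota$ is an $\ell$-adic equivalence, the mark of $t$ at $H$ is also $u^{\dim\tau^H}$.
\end{proof}

To produce classes $y$ we will use the following remark.

\begin{lemma}\label{einv}
Suppose $u^i\neq 1$. If $y\in\pi^s_{2i-1}(B\mu_+)$ is $\ell$-power torsion, then the order of its image in $\pi_{2i-1}Y$ is at least the order of its image in $K_{2i-1}(\CC)$.
\end{lemma}
\begin{proof}
Lift $y$ to a class of degree $2i$ with coefficients in $\Q_\ell/\Z_\ell$. Since $\pi_{2i}Y=0$, the Bockstein $\pi_{2i}(Y;\Q_\ell/\Z_\ell)\to\pi_{2i-1}Y$ is injective. The image of $y$ in $K_{2i-1}(\CC)$ is the image of the lift under $\pi_{2i}(Y;\Q_\ell/\Z_\ell)\to K_{2i}(\CC;\Q_\ell/\Z_\ell)\to K_{2i-1}(\CC)$.
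\end{proof}

\begin{proof}[Proof of Theorem \ref{image}]
Fix $\ell$ and write $W=W_i(L)\otimes\Z_\ell$. As $\pi_{2i-1}^G$ is finite, the $\ell$-primary part of $J_{L,\rho}$ factors through $h_L$ and a homomorphism $\theta\colon W\to\pi^G_{2i-1}\otimes\Z_\ell$. We must show that $\theta(\beta^i)=\pm j_i(\rho)$.

By Lemma \ref{detect} and \eqref{fixed}, we may assume that $G$ is an $\ell$-group. Both $J$ and $h$ are compatible with transfers, so we may enlarge $L$ and assume that it contains the $2\ell$-th roots of unity. Let $\mu$ be the group of all $\ell$-power roots of unity in $L$, and let $m$ be its order. The image of $\chi$ is $1+m\Z_\ell$, which is procyclic, and we choose $a$ so that $u=d_L(a)$ generates it. Then
$$\pi_{2i-1}Y=\Z_\ell(i)/(u^i-1)=W$$
has order $m\ell^{v_\ell(i)}$. By (L4) and Lemma \ref{einv}, there is a $y\in\pi^s_{2i-1}(B\mu_+)$ with image $\partial\beta^i$. Lemma \ref{galois} gives $J_{L,\rho}(a\cdot y)=\pm j_i(\rho)$.

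It remains to see that $h_L(a\cdot y)=\pm\beta^i$ in $W$. The class of $y$ in $H^1(L,\Z_\ell(i))$ maps to an element of $H^1(L,W)$, that is, to a character $\varphi\colon\Gal(\overline{L}/L)\to W$. By naturality of the descent spectral sequence, $\pm\varphi(\sigma)$ is the image of $y$ in $\pi_{2i-1}Y=H^1(\sigma^\Z,\Z_\ell(i))$. So $\varphi(\sigma)=\pm\beta^i$. The duality isomorphism is the composite
$$H^2(L,\Z_\ell(i+1))\to H^2(L,W(1))\xrightarrow{\ \operatorname{inv}\ }W.$$
By (L3) and the cup product formula for the reciprocity map (\cite{serre} XIV \S1),
$$h_L(a\cdot y)=\pm\operatorname{inv}(a\cup\varphi)=\pm\varphi(\rec(a))=\pm\beta^i.$$
All the signs come from conventions, and depend at most on $i$.
\end{proof}

\section{The relations given by the product formula}\label{compsect}

We now prove Theorem \ref{complete}. By Theorem \ref{product} and \eqref{moore}, the map $\sum_vJ_{F_v,\rho}$ factors through a homomorphism $\theta\colon W_i(F)\to\pi^G_{2i-1}$, and the homology in question is the kernel of $\theta$. Choose a finite place $v$, and an isomorphism $\overline{F_v}\simeq\CC$ extending the inclusion of $F$. The group $W_i(F_v)$ maps onto $W_i(F)$, so by Theorem \ref{image} the image of $\theta$ is generated by $j_i(\rho)$. This proves the first assertion. It also shows that the order of $j_i(\rho)$ divides $w_i(F)$ and does not depend on the embedding of $F$.

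Our remaining task is to find the largest order which $j_i(\rho)$ can have.

\subsection{The order of $j_i(\rho)$ for an $\ell$-group}

Let $G$ be an $\ell$-group. A unit $u\in\Z_\ell^\times$ acts on characters by $\xi^{(u)}(g)=\xi(g^u)$. On $KU_G^{-2i}\otimes\Z_\ell=\Z_\ell(i)\otimes R(G)$ the corresponding Adams operation is $\beta^i\xi\mapsto u^i\beta^i\xi^{(u)}$. Writing $\Delta_\xi\subseteq\Z_\ell^\times$ for the stabilizer of $\xi$, the coinvariants of this action are
\begin{equation}\label{coinv}
\bigoplus_\xi\Z_\ell(i)_{\Delta_\xi},
\end{equation}
where $\xi$ runs through representatives for the orbits of irreducible characters.

\begin{proposition}\label{order}
Let $G$ be an $\ell$-group and $i\geq 1$.
\begin{enumerate}
\item The map $\beta^i\rho\mapsto j_i(\rho)\in\pi^G_{2i-1}\otimes\Z_\ell$ is the realification $r$, followed by an injection defined on the $\Z_\ell^\times$-coinvariants of $KO_G^{-2i}\otimes\Z_\ell$.
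\item The induced map on \eqref{coinv} is injective if $\ell$ is odd. If $\ell=2$, its kernel is the sum of the subgroups of order two in certain summands: those with $\xi$ of real type if $i\equiv 0,3\pmod 4$, and those with $\xi$ of quaternionic type if $i\equiv 1,2\pmod 4$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $g$ be a topological generator of $\Z_\ell^\times/\pm1$. By the theorem of Adams and Quillen on the groups $J(X)$ (\cite{adams}, \cite{qadams}), for a finite connected complex $X$ the sequence
$$\widetilde{KO}(X)\otimes\Z_\ell\xrightarrow{\ \psi^g-1\ }\widetilde{KO}(X)\otimes\Z_\ell\xrightarrow{\ J\ }[X,BGL_1S]\otimes\Z_\ell$$
is exact. Apply this to the finite skeleta of $S^{2i}\wedge BG_+$. All the groups are compact, so exactness passes to the limit. The limit of the first two terms is $KO_G^{-2i}\otimes\Z_\ell$ by the Atiyah--Segal theorem \cite{as}, and the limit of the third is $\pi^G_{2i-1}\otimes\Z_\ell$ by (E2). This proves claim 1.

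The group $KO_G^{-2i}$ has one summand for each real irreducible representation. According to the type, this summand is $\pi_{2i}KO$, $\pi_{2i}KU$ or $\pi_{2i}KSp=\pi_{2i+4}KO$. For a complex pair $\xi,\overline{\xi}$, the map $r$ identifies the summand with the coinvariants of $\Z\beta^i\xi\oplus\Z\beta^i\overline{\xi}$ under conjugation. For $\xi$ of real type, $r$ is the map $\pi_{2i}KU\to\pi_{2i}KO$. For $i\equiv 0,1,2,3\pmod 4$ this is, respectively,
$$\Z\xrightarrow{\ 2\ }\Z,\qquad\Z\twoheadrightarrow\Z/2,\qquad\Z\xrightarrow{\ \sim\ }\Z,\qquad\Z\to 0.$$
For $\xi$ of quaternionic type the same list applies with $i+2$ in place of $i$.

The Adams operations commute with $r$. This determines them on $KO_G^{-2i}\otimes\Z_\ell$, since $r$ is onto for odd $i$, while for even $i$ the target is torsion-free and $r$ has finite cokernel. Now pass to coinvariants, one orbit of characters at a time. For complex type $r$ becomes an isomorphism. For the other types $-1\in\Delta_\xi$, so $\Z_\ell(i)_{\Delta_\xi}=\Z_\ell/2$ when $i$ is odd, and claim 2 can be read off from the list.
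\end{proof}

\subsection{Choosing the group}

Let $\Delta\subseteq\Z_\ell^\times$ be the image of the cyclotomic character of $F$. Let $w$ be the order of $\Z_\ell(i)_\Delta$, which is the $\ell$-part of $w_i(F)$.

\begin{proposition}\label{max}
Suppose $w>1$. As $\rho$ runs through the representations of $\ell$-groups over $F$, the largest order of $j_i(\rho)$ in $\pi^G_{2i-1}\otimes\Z_\ell$ is $w/2$ if $\ell=2$ and we are in one of the two exceptional cases of Theorem \ref{complete}, and is $w$ otherwise. It is attained by some $\rho$ with $\rho^G=0$.
\end{proposition}
\begin{proof}
We know that the order divides $w$. Let $E=F(\mu_{2\ell})$, and let $\mu$ be the group of $\ell$-power roots of unity in $E$. Its tautological character has stabilizer $1+|\mu|\Z_\ell$, which is the image of the cyclotomic character of $E$.

Suppose first that $\ell$ is odd. Take $G=\mu$, acting on the $F$-vector space $\rho=E$, and let $\xi$ be the tautological character. We have $\Delta=\Delta_0\times\Delta_\xi$, where $\Delta_0$ has order $[E:F]$, prime to $\ell$. Since $w>1$, the group $\Delta_0$ acts trivially on $\Z_\ell(i)$. The character of $\rho$ is $\sum_{\delta\in\Delta_0}\xi^{(\delta)}$. So the class of $\beta^i\rho$ in \eqref{coinv} is $[E:F]$ times a generator of $\Z_\ell(i)_{\Delta_\xi}=\Z_\ell(i)_\Delta$, and $j_i(\rho)$ has order $w$.

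From now on $\ell=2$. Take $G=\mu\rtimes\Gal(E/F)$, acting on $\rho=E$. Its character is irreducible, with stabilizer $\Delta$. If $-1\notin\Delta$ it is of complex type. If $-1\in\Delta$, then $G$ is dihedral and the character is of real type. By Proposition \ref{order}, the order of $j_i(\rho)$ is always at least $w/2$, and it is $w$ if $-1\notin\Delta$ or $i\equiv 1,2\pmod 4$. We may therefore assume $i\equiv 0,3\pmod 4$. There are three cases.\\

\textit{Case 1: $-1$ is a sum of two squares in $F$.} We must attain $w$, and may assume $-1\in\Delta$. Write $-1=N_{E/F}(z)$. The $F$-linear map $x\mapsto z\overline{x}$ of $E$ has square $-1$, and conjugation by it inverts $\mu$. Together with $\mu$ it generates a generalized quaternion group. The character of this group on $\rho=E$ is irreducible of quaternionic type, with stabilizer $\Delta$. So $j_i(\rho)$ has order $w$.\\

\textit{Case 2: $F$ has a real place.} We must show that $w/2$ kills every $j_i(\rho)$. Embed $F$ in $\R$, so that $\rho$ has a real form $\rho_\R$ and $r(\beta^i\rho)=r(\beta^i)\rho_\R$. If $i\equiv 3\pmod 4$, then $r(\beta^i)=0$. If $i\equiv 0\pmod 4$, then $r(\beta^i)=2b$ for a generator $b$ of $\pi_{2i}KO$. The character of $\rho$ is fixed by $\Delta$, so $w$ kills $b\rho_\R$ in the coinvariants. Either way, claim 1 of Proposition \ref{order} gives the bound.\\

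\textit{Case 3: $F$ is totally imaginary and $-1$ is not a sum of two squares in $F$.} The second condition says that $F$ does not split the quaternion algebra $(-1,-1)_\Q$. By the Hasse principle, some place of $F$ has odd degree over $\Q_2$. As $\Q(\mu_{2^\infty})$ is totally ramified at $2$, it follows that $\Delta=\Z_2^\times$.

Let $i\equiv 0\pmod 4$; we must attain $w$. All the $2$-adic local degrees of $F'=F(\sqrt{2})$ are even, so $-1$ is a sum of two squares in $F'$. The construction of Case 1 gives a representation over $F'$ whose character $\xi$ is of quaternionic type, with $\Delta_\xi=\pm(1+8\Z_2)$. Let $\rho$ be this representation viewed over $F$, so that its character is $\xi+\xi^{(5)}$. The class of $\beta^i\rho$ is $1+5^{-i}$ times a generator of $\Z_2(i)_{\Delta_\xi}$. This group has order $2w$, and $1+5^{-i}\equiv 2\pmod 4$. So $j_i(\rho)$ has order $w$.

Let $i\equiv 3\pmod 4$. Then $w=2$, and we must show that every $j_i(\rho)$ vanishes. The character of $\rho$ is fixed by $\Z_2^\times$, so all characters in the orbit of an irreducible $\xi$ occur in it with the same multiplicity $s$. If $\xi$ is of complex type, their contributions to \eqref{coinv} cancel in conjugate pairs, because $i$ is odd. If $\xi$ is of real type, its whole summand $\Z/2$ lies in the kernel of Proposition \ref{order}. If $\xi$ is of quaternionic type, the contribution is $s\cdot[\Q(\xi):\Q]\in\Z/2$. The degree is a power of two, so we may assume $\Q(\xi)=\Q$. The corresponding simple factor of $\Q[G]$ is then nonsplit at $\infty$ and split at every odd prime. It is therefore a matrix algebra over $(-1,-1)_\Q$. As $F$ does not split it, $s$ is even.
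\end{proof}

\begin{proof}[End of the proof of Theorem \ref{complete}]
For each $\ell$ dividing $w_i(F)$, choose $(G_\ell,\rho_\ell)$ attaining the maximum in Proposition \ref{max} and having no invariant vectors. Let $G=\prod_\ell G_\ell$ act on $\rho=\bigoplus_\ell\rho_\ell$. If $N$ is the kernel of $G\to G_\ell$, then $\rho^N=\rho_\ell$, so $\Phi^Nj_i(\rho)=j_i(\rho_\ell)$. Hence the order of $j_i(\rho)$ is $w_i(F)$ outside the exceptional cases, and is at least $w_i(F)/2$ in them.

Conversely, suppose we are in an exceptional case, and let $(G,\rho)$ be arbitrary. Proposition \ref{max} applies to $\rho^N$ for every subquotient $H/N$ which is a $2$-group. By Lemma \ref{detect}, $w_i(F)/2$ kills the $2$-primary part of $j_i(\rho)$, and hence kills $j_i(\rho)$.
\end{proof}

\section{Closing remarks}\label{remarks}

\subsection{The connective cover}

The $\ell$-adic maps in Theorem \ref{product} are defined on the whole K-theory spectrum. For the integral maps this is impossible, already when $G=1$.

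\begin{proposition}\label{cover}
For no prime $p$ does $J_{\Q_p}\colon K(\Q_p)_{\geq 2}\to Pic(Sp)$ extend to $K(\Q_p)_{\geq 1}$.
\end{proposition}
\begin{proof}
Choose an odd prime $\ell\neq p$, and put $s=v_\ell(p^{\ell-1}-1)$ and $i=(\ell-1)\ell^s$. Quillen \cite{qletter} showed that the odd part of the image of J injects into $K_*(\CC)$. So there is a $y\in\pi^s_{2i-1}$ of order $\ell^{s+1}$ whose image in $K_{2i-1}(\CC)$ has the same order.

Apply Section \ref{imsect} with $L=\rho=\Q_p$, $a=p$ and $G=\mu=1$. The group $\pi_{2i-1}Y=\Z_\ell/(p^i-1)$ has order $\ell^{2s}$. By Lemma \ref{einv}, $y$ maps to $\partial(c\beta^i)$ with $v_\ell(c)\leq s-1$. By Proposition \ref{order}, the $\ell$-part of $j_i(\rho)$ has order $\ell^{s+1}$. So Lemma \ref{galois} gives $J_{\Q_p}(p\cdot y)\neq 0$.

But an extension would send the class $p\in K_1(\Q_p)$ into $\pi_1Pic(Sp)=\{\pm1\}$, and so would kill its product with the odd torsion class $y$.
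\end{proof}

\subsection{Odd degrees}

The product formula holds in all degrees, but beyond $\pi_1$ we have evaluated its terms only in even ones. For $i\geq 2$ and $\ell\neq p$, the $\ell$-part of $J_{L,\rho}$ vanishes on $K_{2i-1}(L)$. Indeed this group comes from the ring of integers, and a $G$-stable lattice in $\rho$ trivializes $J_{L,\rho}$ there, as in Section \ref{proof}. We make no claim about odd degrees when $\ell=p$.

\appendix

\section{Comparison with Clausen's maps}\label{compare}

Here $G=1$. We have already identified our real map with $V\mapsto S^V$. We now check that the $\ell$-component of our $J_{\Q_p}\colon K(\Q_p)_{\geq 2}\to Pic(Sp)$ is the one in Section 3 of \cite{c1}. All spectra are implicitly $\ell$-completed.

\subsection{The wild component}

Let $\ell=p$. The map of \cite{c1} is determined by its restriction to $K(\Z_p)$. This restriction sends a free module $M$ of rank $d$ to the inverse of the sphere $C_*(BM)\otimes_{C^*(BM)}S$, where chains and cochains have coefficients in $S$.

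By Shapiro's lemma, as in \eqref{homology}, extension by zero gives
$$C(M[1/p],M[1/p])\simeq C(M,M)\simeq\colim_nD(M/p^n)_{hM}.$$
Put $B_n=D(M/p^n)^{hM}\simeq C^*(Bp^nM)$ and $B_\infty=\colim_nB_n$. The augmentation $B_\infty\to S$ is an equivalence, because the $B_n$ are uniformly bounded below and the transition maps kill the reduced mod $p$ cohomology of the $Bp^nM$. Cap products make $C(M,M)$ a $B_\infty$-module, and the map $C_*(BM)\to C(M,M)$ from the term $n=0$ is $B_0$-linear. We obtain a monoidal natural map
$$C_*(BM)\otimes_{C^*(BM)}S\simeq C_*(BM)\otimes_{B_0}B_\infty\to C(M,M).$$
Both sides are $p$-complete spheres, and by \eqref{homology} the map $C_*(BM)\to C(M,M)$ is already nonzero on $H_d(-;\FF_p)$. So this is an equivalence.

\subsection{The tame component}

Let $\ell\neq p$. The map of \cite{c1} is the boundary map $K(\Q_p)\to\Sigma K(\FF_p)$ followed by $\Sigma J_{\FF_p}$, where $J_{\FF_p}(V)$ is the automorphism
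$$S\to\prod_VS\simeq\bigvee_VS\to S.$$
By rigidity \cite{suslin}, reduction $K(\Z_p)\to K(\FF_p)$ is an equivalence. The boundary map takes the product of $p\in K_1(\Q_p)$ with $y$ to the reduction of $y$. So the localization sequence shows that
$$K(\Z_p)\vee\Sigma K(\Z_p)\to K(\Q_p),\qquad(x,y)\mapsto x+p\cdot y,$$
is an equivalence. The map of \cite{c1} is null on the first summand, and is $M\mapsto J_{\FF_p}(M/p)$ on the second.

Our map is null on the first summand because the characteristic function of $M$ gives an equivalence $e_M\colon S\to C(M[1/p],M[1/p])$. On the second summand it is given by the action of the scalar $p$, which takes $e_M$ to $e_{pM}$. Both of these maps factor through the middle term of
$$C(M[1/p],M[1/p])\xleftarrow{\ \sim\ }D(M/p)_{hM}\xrightarrow{\ \sim\ }S,$$
where the right arrow comes from $D(M/p)\simeq\bigvee_{M/p}S\to S$. Under this identification $e_{pM}$ becomes the identity and $e_M$ becomes $J_{\FF_p}(M/p)$, naturally and monoidally in $M$. So $p$ acts on $C(M[1/p],M[1/p])$ by the inverse of $J_{\FF_p}(M/p)$, and on $J(M[1/p])$ by $J_{\FF_p}(M/p)$, as required.

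\begin{thebibliography}{99}

\bibitem{adams} J.\ F.\ Adams, \emph{On the groups $J(X)$, II and III}, Topology 3 (1965), 137--171 and 193--222.

\bibitem{as} M.\ F.\ Atiyah and G.\ B.\ Segal, \emph{Equivariant K-theory and completion}, J.\ Differential Geom.\ 3 (1969), 1--18.

\bibitem{at} M.\ F.\ Atiyah and D.\ O.\ Tall, \emph{Group representations, $\lambda$-rings and the J-homomorphism}, Topology 8 (1969), 253--297.

\bibitem{ban} G.\ Banaszak, \emph{Generalization of the Moore exact sequence and the wild kernel for higher K-groups}, Compositio Math.\ 86 (1993), 281--305.

\bibitem{bghs} A.\ Beaudry, P.\ Goerss, M.\ Hopkins and V.\ Stojanoska, \emph{Dualizing spheres for compact $p$-adic analytic groups and duality in chromatic homotopy}, Invent.\ Math.\ 229 (2022).

\bibitem{br} O.\ Braunling, \emph{Hilbert reciprocity using K-theory localization}, arXiv:2111.11580.

\bibitem{car} G.\ Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann.\ of Math.\ 120 (1984), 189--224.

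\bibitem{c1} D.\ Clausen, \emph{$p$-adic J-homomorphisms and a product formula}, arXiv:1110.5851.

\bibitem{c2} D.\ Clausen, \emph{A K-theoretic approach to Artin maps}, arXiv:1703.07842.

\bibitem{c3} D.\ Clausen, \emph{Duality and linearization for $p$-adic Lie groups}, arXiv:2506.18174.

\bibitem{df} W.\ Dwyer and E.\ Friedlander, \emph{Algebraic and etale K-theory}, Trans.\ Amer.\ Math.\ Soc.\ 292 (1985), 247--280.

\bibitem{gm} B.\ Guillou and J.\ P.\ May, \emph{Equivariant iterated loop space theory and permutative $G$-categories}, Algebr.\ Geom.\ Topol.\ 17 (2017).

\bibitem{hs} B.\ Harris and G.\ Segal, \emph{$K_i$ groups of rings of algebraic integers}, Ann.\ of Math.\ 101 (1975), 20--33.

\bibitem{hill} R.\ Hill, \emph{Geometric construction of metaplectic covers of $GL_n$ in characteristic zero}, arXiv:0708.0108.

\bibitem{ks} M.\ Kapranov and A.\ Smirnov, \emph{Cohomology determinants and reciprocity laws: number field case}, unpublished manuscript.

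\bibitem{mm} M.\ Mandell and J.\ P.\ May, \emph{Equivariant orthogonal spectra and $S$-modules}, Mem.\ Amer.\ Math.\ Soc.\ 159 (2002).

\bibitem{milnor} J.\ Milnor, \emph{Introduction to algebraic K-theory}, Ann.\ of Math.\ Studies 72, 1971.

\bibitem{moore} C.\ Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ.\ Math.\ IH\'{E}S 35 (1968).

\bibitem{ns} T.\ Nikolaus and P.\ Scholze, \emph{On topological cyclic homology}, Acta Math.\ 221 (2018), 203--409.

\bibitem{ost} P.\ A.\ \O stv\ae r, \emph{Wild kernels at the prime 2}, Acta Arith.\ 112 (2004).

\bibitem{qadams} D.\ Quillen, \emph{The Adams conjecture}, Topology 10 (1971), 67--80.

\bibitem{qletter} D.\ Quillen, \emph{Letter to Milnor on $\mathrm{Im}(\pi_iO\to\pi_i^s\to K_i\Z)$}, in Lecture Notes in Math.\ 551, 1976, 182--188.

\bibitem{rw} J.\ Rognes and C.\ Weibel, \emph{Two-primary algebraic K-theory of rings of integers in number fields}, J.\ Amer.\ Math.\ Soc.\ 13 (2000), 1--54.

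\bibitem{serre} J.-P.\ Serre, \emph{Local fields}, Graduate Texts in Math.\ 67, 1979.

\bibitem{sul} D.\ Sullivan, \emph{Genetics of homotopy theory and the Adams conjecture}, Ann.\ of Math.\ 100 (1974), 1--79.

\bibitem{suslin} A.\ Suslin, \emph{On the K-theory of local fields}, J.\ Pure Appl.\ Algebra 34 (1984), 301--318.

\bibitem{thomason} R.\ W.\ Thomason, \emph{Algebraic K-theory and \'{e}tale cohomology}, Ann.\ Sci.\ \'{E}cole Norm.\ Sup.\ 18 (1985), 437--552.

\bibitem{kbook} C.\ Weibel, \emph{The K-book}, Graduate Studies in Math.\ 145, 2013.

\end{thebibliography}

\end{document}
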